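\documentclass[12pt, a4paper]{amsart}

\usepackage{amssymb,amsmath}
\usepackage[vmargin=3.2cm, hmargin=3.2cm]{geometry}
\numberwithin{equation}{subsection}

\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\newtheorem{corA}[thmA]{Corollary}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\BV}{\mathcal{BV}}
\newcommand{\MCG}{\mathcal{MCG}}
\newcommand{\grt}{\mathfrak{grt}_1}
\newcommand{\GC}{\mathsf{GC}_2}

\title{The framed little 2-discs operad and the top homology of handlebody groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
  The rational homology of handlebody groups is computed by a graph
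  complex built from the homology of the framed little 2-discs operad.
  We use this complex to determine the highest non-zero rational
  homology group of the genus $g$ handlebody group for every
  $g\geq 7$.  It lies in degree $4g-6$ and is isomorphic to the weight
  $g$ part of the Grothendieck--Teichm\"uller Lie algebra.  It injects
  into the homology of the surface mapping class group, and its
  dimension is given by a closed formula.
\end{abstract}
\maketitle

\section{Introduction}

This paper extracts an exact calculation, valid in all large genera,
from the operadic description of handlebody groups.  We identify the
last non-zero rational homology group, which turns out to be a graded
piece of the Grothendieck--Teichm\"uller Lie algebra $\grt$.

Let $\HH_g$ be the mapping class group of an oriented 3-dimensional
handlebody of genus $g$.  Giansiracusa \cite{Gian} proved that the
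classifying spaces of handlebody groups form the derived modular
envelope of the framed little 2-discs operad.  That cyclic operad is
formal \cite{GS}, so he obtained a graph complex for the cohomology of
$\HH_g$ that depends only on the Batalin--Vilkovisky operad $\BV$.
Willwacher \cite{Will-BV} showed that it can be replaced by a smaller
complex, the Feynman transform of the dual of $\BV$.  The vertices of a
graph in this complex carry cohomology classes of framed configuration
spaces, and we call the total degree of these classes the
\emph{weight} of the graph.

The weight zero part is Kontsevich's commutative graph complex.
Hainaut and Petersen \cite{HP}, building on \cite{CGP} and
\cite{Will-grt}, showed that it contributes a copy of $\grt^{(g)}$, the
$g$th graded piece of $\grt$, to $H_{4g-6}(\HH_g;\Q)$.  This is one
degree below the virtual cohomological dimension (see \cite{PeWa}).
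Borinsky, Br\"uck and Willwacher \cite{BBW} analysed weight one.  The
weights run up to $3g-3$, and these results give lower bounds for the
homology.  Our main theorem treats all weights at once and gives the
matching upper bound.

\begin{thmA}\label{main-theorem}
  For every $g\geq 7$ there is an isomorphism
  \[
  H_{4g-6}(\HH_g;\Q)\cong \grt^{(g)}.
  \]
\end{thmA}

The proof runs as follows.  The weight is a sum over vertices, so the
positive weight part of the graph complex is a retract of a complex of
graphs with one distinguished vertex $y$ of positive weight.  A
monomial of degree $p$ at $y$ involves at most $2p$ of the half-edges
there.  Removing $y$ breaks the graph into pieces, and Harer's bound on
cohomological dimension applies to each piece.  It gives one degree
less for trees than for other pieces, but a tree turns out to matter
only if it uses two of the half-edges involved in the monomial.  This
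count confines positive weight to degrees at most $4g-6$.  To exclude
the last degree we move all the uninvolved half-edges off $y$ by a
change of coordinates.  What remains in that degree is a short list of
necklace-shaped graphs, and the differential is injective on them.

The first half of the argument already shows that there is no homology
above the degree in Theorem \ref{main-theorem}.  This was left open in
\cite{BBW}; for surface mapping class groups it is the theorem of
\cite{CFP,MSS}.

\begin{thmA}\label{vanishing-theorem}
  For every $g\geq 2$, $H_i(\HH_g;\Q)=0$ for $i\geq 4g-5$.
\end{thmA}

\subsection{Betti numbers and the moduli space of curves}
The Deligne--Drinfeld conjecture, that $\grt$ is free on generators in
degrees $3,5,7,\dots$, was recently proved \cite{OpenAI}; see also
\cite{Will-DD,Hirose}.  We use it only for the formula in part (1)
below.  Let $P_d$ be the Perrin numbers, defined by $P_0=3$, $P_1=0$,
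$P_2=2$ and $P_d=P_{d-2}+P_{d-3}$, and let $\MCG_g$ be the mapping
class group of the closed surface of genus $g$.

\begin{corA}\label{corollary}
  Let $g\geq 7$.
  \begin{enumerate}
  \item The highest non-zero rational Betti number of $\HH_g$ is
    \[
    b_{4g-6}(\HH_g)=\frac1g\sum_{d\mid g}\mu(g/d)\,P_d .
    \]
  \item The map $H_{4g-6}(\HH_g;\Q)\to H_{4g-6}(\MCG_g;\Q)$ is
    injective.  Under Poincar\'e duality its image is the
    Chan--Galatius--Payne subspace $W_0H^{2g}_c(\mathcal{M}_g;\Q)$.
  \end{enumerate}
\end{corA}

For $g=7,\dots,16$ these Betti numbers are $1,1,1,1,2,2,3,3,4,5$.  Our
argument does not determine $H_{4g-6}(\HH_g;\Q)$ for $g\leq 6$, and it
does not determine any lower degree.

Several of our tools are adapted from earlier work.  Cutting a graph at
a special vertex, with two kinds of half-edges there, is the method of
Payne and Willwacher \cite{PaWi}.  The change of coordinates in section
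\ref{moving-section} is a version of an isomorphism of Turchin and
Willwacher \cite{TW}; we prove it in full because our graphs have loops.
Pulling all edges off a special vertex to prove acyclicity is the
argument of Kontsevich and Lambrechts--Voli\'c \cite{LV}.

\section{The Batalin--Vilkovisky graph complex}

All vector spaces and (co)homology groups are over $\Q$.

\subsection{The cooperad}\label{cooperad-section}
For a finite set $S$, let $C(S)$ be the cohomology of the mapping class
group of a 3-ball with boundary discs labelled by $S$.  Thus $C(S)=\Q$
for $|S|\leq 1$, and $C(S)$ is an exterior algebra on a class $\theta$
of degree one for $|S|=2$.  We write $C_p(S)$ for the part of degree
$p$, and call $p$ the \textbf{weight}.  Gluing balls along discs gives
cocomposition maps
\[
C(A\sqcup B)\to C(A\sqcup\{e\})\otimes C(B\sqcup\{e'\}).
\]
In arities at least two this is the cyclic cooperad dual to $\BV$.

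Each $C_p$ is a covariant functor on the category of finite sets.
Indeed, given $f\colon S\to T$, glue onto each disc $t\in T$ a ball
whose remaining discs are labelled by $f^{-1}(t)$, and pull back
cohomology classes.  The component of the cocomposition above in
$C_p\otimes C_0$ is induced by the map collapsing $B$ to $e$.

Once a disc $0$ is singled out, $C(S\sqcup\{0\})$ is the cohomology of
the space of framed configurations of $S$ in the plane
\cite{Arnold,Getzler}.  It is the graded commutative algebra generated
by classes $\theta_a$ and $\omega_{ab}=\omega_{ba}$ of degree one, for
distinct $a,b\in S$, subject to
\begin{equation}\label{arnold}
\omega_{ab}\omega_{bc}+\omega_{bc}\omega_{ca}+\omega_{ca}\omega_{ab}=0.
\end{equation}
A map $f\colon S\to T$ acts by $\theta_a\mapsto\theta_{f(a)}$ and
$\omega_{ab}\mapsto\omega_{f(a)f(b)}$, where $\omega_{tt}$ means
$\theta_t$.

\subsection{Graphs}
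Graphs may have loops, multiple edges and legs.  Legs are not counted
as edges, and the \textbf{genus} of a connected graph is its first
Betti number.  A vertex with set of half-edges $S$ is decorated by a
homogeneous element of $C(S)$.  It is \textbf{stable} if $|S|\geq 3$,
or if $|S|=2$ and the decoration has weight one.

\begin{definition}
  The complex $F(g,n)$ is spanned by connected graphs of genus $g$ with
  $n$ labelled legs and stable decorated vertices.  The degree of a
  graph is its number of edges plus its total weight.  The differential
  splits a vertex into two stable vertices joined by a new edge, in all
  possible ways, using the cocompositions.
\end{definition}

This is the Feynman transform of \cite{GK}, in the conventions of
\cite{BBW}.  Edges are odd, isomorphic graphs are identified with the
Koszul sign, and a new edge is always placed first.  In particular a
graph is zero if it has an automorphism that preserves the decorations
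and exchanges exactly two edges.  The differential preserves weight.

The \textbf{level} of a graph of degree $j$ in $F(g,n)$ is
\[
\ell=j-(2g-2+n).
\]
We call the graph with one trivalent vertex of weight zero a
\textbf{tripod} if it has three legs, and a \textbf{tadpole} if it has
one leg and a loop.  These span the weight zero parts of $F(0,3)$ and
$F(1,1)$ respectively.

All our complexes are finite-dimensional once the Euler characteristic
and the weight are fixed.  We shall often \emph{filter by} a quantity
that every term of the differential changes weakly in one direction.
Passing to the associated graded complex discards the terms that change
it strictly.  If the result has no cohomology in some degree, then
neither does the original complex.

\subsection{What is known about $F(g,n)$}
Let $\HH_{g,n}$ be the mapping class group of the genus $g$ handlebody
with $n$ marked points on its boundary.  We rely on two theorems.  The
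first combines the main theorem of \cite{Gian}, in the form stated in
\cite[Theorem 1.1]{BBW}, with \cite[Theorem 1.2]{Will-BV}.

\begin{theorem}[Giansiracusa, Willwacher]\label{duality}
  If $2g+n\geq 3$ then
  \[
  H^j(F(g,n))\cong H_{6g-6+2n-j}(\HH_{g,n}).
  \]
\end{theorem}

For $g\geq 2$ and $k\in\mathbb{Z}$, the weight zero part of
$H^{2g+k}(F(g,0))$ is the part of $H^k(\GC)$ of loop order $g$, where
$\GC$ is Kontsevich's graph complex.  Allowing loops does not change
this cohomology; see \cite{Will-grt,CGP}.

\begin{theorem}[Willwacher \cite{Will-grt}]\label{weight-zero}
  For $g\geq 2$, the weight zero part of $H^j(F(g,0))$ vanishes for
  $j<2g$ and is isomorphic to $\grt^{(g)}$ for $j=2g$.
\end{theorem}

It therefore remains to show that the positive weight part of $F(g,0)$
has no cohomology in levels $\ell\leq 1$ (Theorem
\ref{vanishing-theorem}) or, for $g\geq 7$, in level $2$ (Theorem
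\ref{main-theorem}).  We start from the following bounds.

\begin{lemma}\label{harer}
  The cohomology of $F(h,n)$ lies in the following levels.
  \begin{enumerate}
  \item If $h\geq 1$ and $n\geq 1$, in levels $\geq 0$.
  \item If $h\geq 2$ and $n=0$, in levels $\geq 1$.
  \item If $h=0$ and $n\geq 2$, in levels $\geq -1$.  The cohomology in
    level $-1$ has weight zero and is spanned by trivalent trees.
  \end{enumerate}
\end{lemma}
\begin{proof}
  The group $\HH_{h,n}$ is a subgroup of the mapping class group of its
  boundary.  By Harer \cite{Harer}, the latter has virtual
  cohomological dimension $4h-4+n$, $4h-5$ and $n-3$ in the three
  cases (with $n\geq 3$ in the last).  The bounds follow from Theorem
  \ref{duality}.

  For $h=0$ and $n\geq 3$, the cohomology in level $-1$ is
  $H_{n-3}(\mathcal{M}_{0,n})$, of dimension $(n-2)!$.  The weight zero
  part accounts for all of it, since trivalent trees modulo the Jacobi
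  relation span a space of that dimension.  Finally, $F(0,2)$ is
  spanned by chains of $k\geq 1$ bivalent vertices, of level $2k-1$.
\end{proof}

\section{Graphs with a special vertex}

\subsection{Modules}
By a \textbf{module} of degree $p$ we mean a functor $N$ from finite
sets to vector spaces placed in degree $p$.  We shall use the constant
module $\Q$ of degree zero, the modules $C_p$, and, for $p\geq 1$ and
$i\geq 0$, the modules
\[
N_{p,i}(S)=C_p(S\sqcup\{0,1,\dots,i\}).
\]

Use the disc $0$ to write elements of $N_{p,i}(S)$ as polynomials in
the classes $\theta_a$ and $\omega_{ab}$.  Given a monomial, call an
element of $S$ \textbf{marked} if it occurs as an index.  The relation
\eqref{arnold} respects the set of marked elements, so
\begin{equation}\label{marked-decomposition}
N_{p,i}(S)=\bigoplus_{A\subset S}N_{p,i}^\circ(A),
\end{equation}
where $N^\circ_{p,i}(A)$ is spanned by the monomials whose set of marked
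elements is $A$.  A map $f$ takes $N^\circ_{p,i}(A)$ to
$N^\circ_{p,i}(f(A))$.  Since each generator has at most two indices,
\begin{equation}\label{two-p}
N^\circ_{p,i}(A)=0\quad\text{if }|A|>2p.
\end{equation}
For the constant module we regard every element of $S$ as unmarked.

\begin{definition}
  Let $N$ be a module of degree $p$.  The complex $G(N)$ is spanned by
  connected graphs without legs that have one \textbf{special vertex}
  $y$, of any valence, decorated by an element of $N$.  The other
  vertices are called \textbf{ordinary}.  They are stable and decorated
  as before, and their total weight is the \textbf{ambient weight}.

  The differential splits ordinary vertices, and for every set $B$ of
  at least two half-edges at $y$ it \textbf{pulls $B$ off $y$}.  That
  is, it moves $B$ to a new vertex of weight zero, joins this vertex to
  $y$ by a new edge, and applies to the decoration of $y$ the map that
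  collapses $B$ to the new half-edge.
\end{definition}

The degree of such a graph is the number of edges plus $p$ plus the
ambient weight, and its level is the degree minus $2g-2$, where $g$ is
the genus.  The differential preserves genus and ambient weight.

\subsection{Marking a vertex of positive weight}

\begin{proposition}\label{reduction}
  Fix $g\geq 2$ and an integer $\ell$.  Suppose that, for all $p\geq 1$
  and $i\geq 0$, the genus $g$ part of $G(N_{p,i})$ has no cohomology in
  level $\ell-i$.  Then the positive weight part of $F(g,0)$ has no
  cohomology in level $\ell$.
\end{proposition}
\begin{proof}
  Let $F'$ be spanned by pairs $(\gamma,v)$, where $\gamma$ is a graph
  in $F(g,0)$ and $v$ is a vertex of positive weight.  The differential
  splits vertices as in $F(g,0)$.  When $v$ itself is split, we sum
  over the choice of one of the two new vertices, retaining only
  choices of positive weight.  Consider the maps
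  \[
  F(g,0)\to F'\to F(g,0),\qquad
  \gamma\mapsto\sum_v(\gamma,v),\qquad
  (\gamma,v)\mapsto \mathrm{wt}(v)\,\gamma .
  \]
  They are chain maps, the second because weights add under
  cocomposition.  Their composite multiplies each graph by its total
  weight.  Hence the positive weight part of $F(g,0)$ is a retract of
  $F'$.

  Filter $F'$ by the weight of $v$.  The associated graded complex is
  the genus $g$ part of $\bigoplus_{p\geq 1}G(C_p)$.  Alternating sums
  of the inclusions that omit one element of $\{0,\dots,i\}$ give a
  complex of modules
  \[
  0\to C_p\to N_{p,0}\to N_{p,1}\to\cdots .
  \]
  It is exact on every nonempty set $S$: choose $s\in S$, and take as
  contracting homotopy the maps sending $0$ to $s$ and $k$ to $k-1$ for
  $k\geq 1$.  In positive genus the special vertex has at least one
  half-edge.  So $G(C_p)$ is resolved by the complexes $G(N_{p,i})$,
  with the $i$th shifted up by $i$, and the claim follows.
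\end{proof}

\subsection{Cutting at the special vertex}\label{pieces-section}
Remove $y$ from a graph in $G(N_{p,i})$ or $G(\Q)$.  We call the
components of what remains its \textbf{pieces}.  Each half-edge at $y$
gives a leg of some piece, and this leg is marked or unmarked.

A piece $c$ with at least one vertex is a graph in some $F(h_c,n_c)$,
and so it has a degree $j_c$ and a level $\ell(c)$.  A piece with no
vertex, coming from a loop at $y$, is called an \textbf{arc}.  We give
it $h_c=0$, $n_c=2$ and $j_c=\ell(c)=-1$.

The degree of the whole graph is $p+\sum_c(j_c+n_c)$, and its genus is
$\sum_c a(c)$, where
\[
a(c)=h_c+n_c-1\geq 1.
\]
Its level is therefore $\ell=2+p+\sum_c\ell(c)$.  If the piece $c$ has
$m_c$ marked legs and $m=\sum_c m_c$, we can rewrite this as
\begin{equation}\label{count}
2(\ell-2)=(2p-m)+\sum_c\big(m_c+2\ell(c)\big).
\end{equation}
The first term on the right is non-negative by \eqref{two-p}.

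Splitting an ordinary vertex changes neither $h_c$ nor $n_c$.  Pulling
$B$ off $y$ merges the pieces that meet $B$ into one, and the numbers
$a(c)$ add.

\section{Proof of Theorem \ref{vanishing-theorem}}

We will show that, on cohomology, every term on the right of
\eqref{count} may be taken to be non-negative.

\subsection{A single marked piece}
For a nonempty finite set $A$, let $E(A)$ be the complex spanned by
single pieces whose marked legs are labelled by $A$ and which have any
number of unlabelled unmarked legs.  As in $G(N_{p,i})$, each leg of
the piece counts as part of an edge ending at $y$.  The differential
splits ordinary vertices and pulls off those sets $B$ that contain at
most one marked leg.  We grade $E(A)$ by the level of the piece.

\begin{lemma}\label{single-piece}
  The cohomology of $E(A)$ lies in levels $\geq -1$.  It lies in levels
  $\geq 0$ in positive weight, and also whenever $|A|=1$.
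\end{lemma}
\begin{proof}
  Filter by the number of legs.  The associated graded complex is a sum
  of arcs and of coinvariants of the complexes $F(h,n)$ under
  permutations of the unmarked legs.  Lemma \ref{harer} gives the first
  claim and the claim about positive weight.

  Now let $|A|=1$ and let the weight be zero.  The complex splits
  according to the value of $a(c)$.  The summand with $a(c)=1$ is
  spanned by the arc with one marked end and by the tadpole.  The
  differential takes the first to the second, so this summand is
  acyclic.

  If $a(c)\geq 2$, then by Lemma \ref{harer} only trivalent trees with
  at least three legs can contribute to level $-1$.  Such a tree has
  just one marked leg, so some vertex carries two unmarked legs.
  Exchanging them is an odd automorphism, and the tree is zero.
\end{proof}

\subsection{The estimate}
The two parts of the next proposition are proved together, by induction
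on the ambient weight $w$.

\begin{proposition}\label{estimate}
  The following hold in ambient weight $w$.
  \begin{enumerate}
  \item If $w=0$, the cohomology of $G(\Q)$ is spanned by the graph
    consisting of $y$ alone, which has level $2$.  If $w>0$, it lies in
    levels $\geq 3$.
  \item The cohomology of $G(N_{p,i})$ lies in levels $\geq 2$ if
    $w=0$, and in levels $\geq 3$ if $w>0$.
  \end{enumerate}
\end{proposition}
\begin{proof}
  \emph{Part (1) in weight $w$ follows from part (2) in smaller
  weights.}  Let $R$ be the complex defined like $G(N)$, with two
  changes.  The special vertex, with set of half-edges $S$, is decorated
  by an element of $C(S\sqcup\{0\})$ of any weight.  In pulling off a set
  $B\subset S$ we use the whole cocomposition, and we keep every term in
  which the new vertex is stable.

  Call a graph in $R$ \emph{tailed} if $y$ is univalent of weight zero.
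  Filter $R$ by the number of ordinary vertices, reduced by one for
  tailed graphs.  The only remaining term of the differential pulls off
  all half-edges together with the entire decoration.  It is a bijection
  from the untailed graphs, other than $y$ alone, to the tailed graphs.
  So the cohomology of $R$ is spanned by $y$ alone.

  The graphs in which $y$ has weight zero form the subcomplex
  $G(\Q)\subset R$.  In total weight zero this is all of $R$.  In total
  weight $w>0$, the quotient $R/G(\Q)$, filtered by the weight $p$ of
  $y$, has graded pieces $G(N_{p,0})$ in ambient weight $w-p$, for
  $1\leq p\leq w$.  Their cohomology lies in levels $\geq 2$.  The long
  exact sequence shows that the cohomology of $G(\Q)$ lies in levels
  $\geq 3$.

  \emph{Part (2) in weight $w$ follows from part (1) in weights at most
  $w$.}  Call a piece \emph{marked} if it has a marked leg.  We apply
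  three filtrations to $G(N_{p,i})$ in turn.
  \begin{itemize}
  \item Filtering by the sum of $a(c)$ over the marked pieces discards
    the terms that merge a marked piece with an unmarked one.
  \item Filtering by the number of marked pieces discards the terms that
    merge two marked pieces.
  \item Filtering by $m$ discards the terms that pull off two or more
    marked legs.
  \end{itemize}
  What remains is a direct sum of coinvariants, under finite groups, of
  complexes
  \[
  N^\circ_{p,i}(A)\otimes G(\Q)\otimes E(A_1)\otimes\cdots\otimes E(A_r),
  \qquad A=A_1\sqcup\cdots\sqcup A_r .
  \]
  Here the factor $G(\Q)$ records the unmarked pieces.

  Evaluate the right side of \eqref{count} on the cohomology of this
  tensor product.  By part (1), the unmarked pieces contribute $0$ in
  total if their weight is zero, and at least $2$ otherwise.  By Lemma
  \ref{single-piece}, a marked piece contributes $m_c+2\ell(c)\geq 0$,
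  and at least $1$ if its weight is positive.  Hence $\ell\geq 2$, with
  strict inequality if $w>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{vanishing-theorem}]
  By Propositions \ref{reduction} and \ref{estimate}, the positive weight
  part of $H^j(F(g,0))$ vanishes for $j\leq 2g-1$.  The weight zero part
  vanishes by Theorem \ref{weight-zero}.  Now apply Theorem
  \ref{duality}.
\end{proof}

We shall need one consequence in the next section.

\begin{corollary}\label{one-leg}
  For $h\geq 2$, the complex $F(h,1)$ has no cohomology in level $0$.
\end{corollary}
\begin{proof}
  This cohomology group is $H_{4h-3}(\HH_{h,1})$.  The group $\HH_{h,1}$
  is an extension of $\HH_h$ by the fundamental group of the boundary
  surface, and $\HH_h$ has virtual cohomological dimension at most
  $4h-5$.  The Hochschild--Serre spectral sequence therefore gives
  $H_{4h-3}(\HH_{h,1})\cong H_{4h-5}(\HH_h)=0$.
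\end{proof}

\section{Proof of Theorem \ref{main-theorem}}

\subsection{Outline of the proof}
Take $\ell=2$ in Proposition \ref{reduction}.  Proposition
\ref{estimate} verifies its hypothesis for all $i\geq 1$, and for $i=0$
in positive ambient weight.  One case is left.

\begin{proposition}\label{last-case}
  In ambient weight zero and genus $g\geq 7$, the complex $G(N_{p,0})$
  has no cohomology in level $2$.
\end{proposition}

From now on $N=N_{p,0}$ and the ambient weight is zero.  Ordinary
vertices are thus undecorated and at least trivalent.

The difficulty is that $y$ can have arbitrarily many unmarked
half-edges.  We first move them to a second special vertex $z$, where
they no longer interact with the decoration.  We then break the
decoration of $y$ into clusters and treat one connected component at a
time.  In level $2$ the components can be listed, and the differential
can be computed on each of them.

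\subsection{Moving the unmarked half-edges}\label{moving-section}
Consider graphs, not necessarily connected, with two special vertices:
$y$, decorated by $N$, and $z$, undecorated and of any valence.  The
level of such a graph is its degree plus $2\chi-2$, where $\chi$ is its
Euler characteristic.  Let $\delta$ be the operator that splits
ordinary vertices and pulls sets of at least two half-edges off $y$ or
off $z$.

Let $L^z$ be spanned by the graphs in which $z$ is isolated, and let
$L^y$ be spanned by those in which every half-edge at $y$ is marked.
The ambient weight zero part of $G(N)$ is a direct summand of
$(L^z,\delta)$, with the same degrees and levels.

On $L^y$ we need one more operator.  For each nonempty set $B$ of
half-edges at $z$, create a new ordinary vertex carrying a new loop and
move $B$ to it, without joining it to $z$.  Let $\tau$ be the sum of
these operations.

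\begin{proposition}\label{moving}
  There is an isomorphism $(L^z,\delta)\cong(L^y,\delta+\tau)$ that
  preserves degree and level.
\end{proposition}
\begin{proof}
  Let $\widetilde L$ be spanned by all graphs with special vertices $y$
  and $z$, where now ordinary vertices may have any valence.  Define an
  operator $d$ on $\widetilde L$ by pulling an arbitrary, possibly empty,
  set of half-edges off an arbitrary vertex.  Terms at ordinary vertices
  have coefficient $1/2$, and terms at $y$ and $z$ have coefficient $1$.

  Suppose that $\gamma$ is a graph with one half-edge not attached to
  any vertex.  Write $\gamma_v$ for the result of attaching it to $v$,
  as an unmarked half-edge if $v=y$.  Let $I\subset\widetilde L$ be
  spanned by the sums $\sum_v\gamma_v$ over all vertices.  Then
  $d(I)\subset I$.  Indeed, when $v$ is split in $\gamma_v$, the extra
  half-edge goes to either of the two resulting vertices, so
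  $d(\sum_v\gamma_v)=\sum_{v'}(d\gamma)_{v'}$.  At $y$ this uses the
  functoriality of $N$.

  Let $\rho_z$ replace every half-edge at $z$ by minus the sum of its
  attachments to all the other vertices.  Let $\rho_y$ do the same for
  every unmarked half-edge at $y$; this is well defined by
  \eqref{marked-decomposition}.  Each of these maps is a projection that
  kills $I$ and is the identity modulo $I$.  Hence each has kernel $I$,
  and they restrict to mutually inverse isomorphisms between their
  images.  Neither lowers the valence of an ordinary vertex.  They
  therefore give inverse isomorphisms between $L^z$ and $L^y$, and
  \begin{equation}\label{intertwine}
  \rho_y\,(\rho_z d)=(\rho_y d)\,\rho_y\quad\text{on }L^z .
  \end{equation}

  We compute $\rho_zd$ on $L^z$.  The terms of $d$ that do not occur in
  $\delta$ create a bivalent or a univalent ordinary vertex.  The
  bivalent terms subdivide an edge.  Each subdivision arises once from
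  each end of the edge, with opposite signs, so these terms cancel.  The
  univalent terms attach a new univalent vertex to each existing vertex.
  Applying $\rho_z$ to the one attached to $z$ cancels all the others,
  and leaves one further term in which the new edge has both ends at the
  new vertex.  Thus $\rho_zd=\delta-o$, where $o$ adds a disjoint vertex
  carrying a loop.  The same computation, with $y$ in place of $z$, gives
  $\rho_yd=\delta-o$ on $L^y$.

  Finally, $\rho_y\,o=(o+\tau)\rho_y$ on $L^z$.  This is because, after
  $o$ is applied, each half-edge that $\rho_y$ could send to $z$ can also
  be sent to the new vertex.  Adding this identity to \eqref{intertwine}
  gives $\rho_y\,\delta=(\delta+\tau)\rho_y$.
\end{proof}

\subsection{Clusters}
Given a monomial decorating $y$ in $L^y$, join the half-edges $a$ and
$b$ whenever $\omega_{ab}$ is a factor.  We call the resulting
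equivalence classes \textbf{clusters}.  The weight of a cluster is the
number of factors whose indices lie in it.  The relation \eqref{arnold}
respects clusters and their weights, and the space of decorations with
given clusters is a tensor product over those clusters.

A cluster of weight $w$ has $w\geq 1$ and at most $w+1$ elements.  A
cluster of weight one is either a \textbf{pair}, with decoration
$\omega_{ab}$, or a \textbf{twist}, with decoration $\theta_a$.

Filter $L^y$ by the number of clusters, and then by the number of
half-edges in clusters of weight at least two.  The only terms at $y$
that remain are those that pull off a pair.  Such a term replaces the
pair by a twist attached to a new trivalent vertex.  We write
$\delta_y$ for the sum of these terms.

We may now regard each cluster as a separate vertex, and we use the word
\emph{connected} in this sense.  The operator $\delta$ preserves the
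number of connected components, and $\tau$ does not decrease it.  After
filtering by this number we obtain a complex
\begin{equation}\label{kunneth}
Z\otimes\mathrm{Sym}(W).
\end{equation}
Here $Z$ is spanned by the connected graphs containing $z$, and $W$ by
the connected graphs not containing $z$.  In $Z$, terms of $\tau$ that
disconnect the graph are set to zero.  We have taken the sum over all
$p\geq 0$ in writing \eqref{kunneth}.

Pieces are now obtained by removing both $z$ and the clusters, and $m_c$
is the number of legs of $c$ that end on clusters.  Define the
\textbf{cost} of a cluster of weight $w$ with $k$ elements to be $2w-k$,
and the cost of a piece to be $m_c+2\ell(c)$.  The cost of a graph is
the sum of the costs of its clusters and pieces.  The computation
leading to \eqref{count} shows that a graph of level $\ell$ has cost
$2(\ell-2)$.  The cost of each component is also even, since it is twice
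the sum of the weights of its clusters and the levels of its pieces.

\begin{lemma}\label{costs}
  Every cluster has cost $\geq 0$.  Every non-zero cohomology class of
  pieces with no leg at $z$ has cost $\geq 0$.  Among these,
  \begin{enumerate}
  \item cost $0$ occurs only for pairs and arcs;
  \item cost $1$ occurs only for twists, clusters of weight two with
    three elements, tripods and tadpoles.
  \end{enumerate}
\end{lemma}
\begin{proof}
  For a cluster, $2w-k\geq w-1$, which gives the claims.  For pieces we
  use Lemma \ref{harer}.  A tree with $n$ legs has cost at least $n-2$.  A
  piece of positive genus with $n\geq 1$ legs has cost at least $n$, and a
  piece without legs has cost at least $2$.  A piece of positive genus and
  cost $1$ has one leg and level $0$.  By Corollary \ref{one-leg} it has
  genus one, so it is the tadpole.
\end{proof}

\subsection{Components not containing $z$}

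\begin{lemma}\label{W-lemma}
  The cohomology of $W$ has cost $\geq 2$.
\end{lemma}
\begin{proof}
  Filter by the number of pairs.  The first page of the spectral sequence
  is obtained by taking the cohomology of each piece, and its differential
  is induced by $\delta_y$.  By Lemma \ref{costs}, this page has no terms
  of negative cost.  Its terms of cost $0$ are the necklaces made of
  $k\geq 1$ pairs alternating with $k$ arcs.

  The operator $\delta_y$ takes such a necklace to a sum of $k$ graphs.
  In each of them a twist is attached to a tripod, or to a tadpole if
  $k=1$, and all other pieces are arcs.  The complexes of these pieces are
  one-dimensional, so the first page introduces no relations among such
  graphs.  Contracting the edge at the twist, and replacing the twist by a
  pair, recovers $k$ times the necklace.  Hence $\delta_y$ is injective in
  cost $0$.
\end{proof}

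\subsection{The component containing $z$}
The graph consisting of $z$ alone spans a direct summand of $Z$.  Let
$Z'$ be the complementary summand.  Let $\overline Z$ be the associated
graded complex of $Z'$ for the number of pairs, so that $\delta_y$ has
been discarded.  The graphs in which $z$ is univalent and joined directly
to a cluster span a subcomplex $Z_1\subset\overline Z$.  Its differential
only splits ordinary vertices.

\begin{lemma}\label{univalent}
  The inclusion $Z_1\subset\overline Z$ is a quasi-isomorphism.
\end{lemma}
\begin{proof}
  The quotient is $X_2\oplus X_1$, where in $X_2$ the vertex $z$ is at
  least bivalent, and in $X_1$ it is univalent and joined to an ordinary
  vertex.  Filter by the number of ordinary vertices, reduced by one on
  $X_1$.  The remaining differential is a map $s+t\colon X_2\to X_1$.  The
  term $s$ pulls all half-edges off $z$.  The term $t$ is the part of
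  $\tau$ that moves all half-edges at $z$ except one.

  The map $s$ is an isomorphism, whose inverse contracts the edge at $z$.
  We examine $s^{-1}t$.  If $\gamma$ has no loop at $z$, then every graph
  in $s^{-1}t(\gamma)$ has one more loop than $\gamma$, counting loops at
  $z$ and at ordinary vertices.

  Suppose instead that $\gamma$ has a loop at $z$.  If both of its ends are
  moved, then the new vertex has two loops and the term is zero.  Each of
  the two terms in which one end stays at $z$ contributes $\pm\gamma$ to
  $s^{-1}t(\gamma)$, with the same sign.

  Thus $s^{-1}t$ is triangular with diagonal entries $0$ and $\pm2$.  It
  follows that $s+t=s(1+s^{-1}t)$ is invertible, and the quotient is
  acyclic.
\end{proof}

\begin{lemma}\label{Z-lemma}
  The cohomology of $Z'$ has cost $\geq 0$.  In cost $0$ it vanishes in
  degrees $\geq 14$.
\end{lemma}
\begin{proof}
  Filter by the number of pairs.  By Lemma \ref{univalent}, the first page
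  is $H(Z_1)$, which is obtained by taking the cohomology of each piece.
  The arc joining $z$ to a cluster has cost $-1$.  Everything else has
  non-negative cost by Lemma \ref{costs}, and the total is even.  This
  proves the first claim.

  A term of cost $0$ therefore consists of the arc at $z$, some number $k$
  of pairs, arcs between clusters, and exactly one \emph{exceptional} part
  from the list in Lemma \ref{costs}(2).  Counting half-edges, its degree
  is $2k+4$ if the exceptional part is a cluster of weight two, and $2k+2$
  in the other three cases.  So in degrees $\geq 14$ we have $k\geq 5$.

  Call a pair \emph{interior} if both of its half-edges lie on arcs leading
  to other pairs.  No arc joins a pair to itself, because the graph is
  connected and contains $z$.  At most one pair is adjacent to $z$, and at
  most three are adjacent to the exceptional part.  Hence there is at least
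  one interior pair.

  The differential $d_1$ on the first page is induced by $\delta_y$.  Consider
  first the term that pulls off a pair adjacent to $z$.  It has $z$ joined
  to a trivalent ordinary vertex, which is in turn joined to a twist.  Let
  $\gamma'$ be obtained from this term by contracting the edge at $z$.  In
  $\gamma'$ the vertex $z$ is a bivalent cut vertex, so every term of $\tau$
  disconnects the graph.  All ordinary vertices of $\gamma'$ are trivalent,
  so none can be split.  The term we are considering is therefore, up to
  sign, the coboundary of $\gamma'$ in $\overline Z$, and it does not
  contribute to $d_1$.  All other terms of $\delta_y$ lie in $Z_1$.

  Define a map $\pi$ on $H(Z_1)$ as follows.  On a graph whose pieces are
  arcs, tripods and tadpoles, sum over the twists that are attached to a
  tripod whose other two legs end on pairs.  For each such twist, undo
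  $\delta_y$ by contracting the edge at the twist and replacing the twist by
  a pair.  On summands involving any other kind of piece, let $\pi$ be zero.

  Pulling off an interior pair creates exactly one twist of this kind.
  Pulling off any other pair creates none: either the new vertex becomes part
  of a larger piece, or it forms a tripod with a leg on the exceptional
  cluster.  Hence $\pi d_1$ multiplies each generator of cost $0$ by its
  number of interior pairs.  This number is positive in degrees $\geq 14$, so
  $d_1$ is injective there.
\end{proof}

\subsection{Completing the proofs}

\begin{proof}[Proof of Proposition \ref{last-case}]
  A class of genus $g$ and level $2$ has degree $2g\geq 14$.  By Proposition
  \ref{moving}, it suffices to show that \eqref{kunneth} has no cohomology of
  cost $0$ in degrees $\geq 14$.  Apply the K\"unneth formula.  By Lemmas
  \ref{W-lemma} and \ref{Z-lemma}, a class of cost $0$ has no factor from $W$.
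  It then lies in $H(Z')$, since its degree is positive, and so it vanishes by
  Lemma \ref{Z-lemma}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main-theorem}]
  Let $g\geq 7$.  By Propositions \ref{reduction}, \ref{estimate} and
  \ref{last-case}, the group $H^{2g}(F(g,0))$ is concentrated in weight zero.
  Theorems \ref{duality} and \ref{weight-zero} now give
  \[
  H_{4g-6}(\HH_g)\cong H^{2g}(F(g,0))\cong\grt^{(g)}. \qedhere
  \]
\end{proof}

\begin{proof}[Proof of Corollary \ref{corollary}]
  The dimensions $b_n$ of the graded pieces of the free Lie algebra on
  generators of degrees $3,5,7,\dots$ satisfy
  \[
  \prod_{n\geq 1}(1-x^n)^{b_n}=\frac{1-x^2-x^3}{1-x^2}.
  \]
  We have $-\log(1-x^2-x^3)=\sum_{d\geq1}P_dx^d/d$, and the denominator affects
  only $b_2$.  M\"obius inversion gives the stated formula for $b_g$.  This
  number is positive for $g\geq 7$: there is a generator in degree $g$ if $g$ is
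  odd, and a non-zero bracket of the generators of degrees $3$ and $g-3$ if $g$
  is even.  Part (1) now follows from Theorems \ref{main-theorem} and
  \ref{vanishing-theorem}.

  Hainaut and Petersen \cite{HP} show that the isomorphism
  $\grt^{(g)}\cong W_0H_c^{2g}(\mathcal{M}_g)$ of \cite{CGP}, followed by the
  inclusion into $H_c^{2g}(\mathcal{M}_g)\cong H_{4g-6}(\MCG_g)$, factors as
  \[
  \grt^{(g)}\to H_{4g-6}(\HH_g)\to H_{4g-6}(\MCG_g).
  \]
  The first map is thus injective, and by Theorem \ref{main-theorem} its source
  and target have the same finite dimension.  It is therefore an isomorphism,
  which proves part (2).
\end{proof}

\end{document}
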